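\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,bm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\sQ}{{}^{*}\mathbb{Q}}
\newcommand{\sZ}{{}^{*}\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pp}{\mathfrak{p}}

\title[$\ell^p$-improving for curves with missing degrees]{The $\ell^p$-improving conjecture for discrete curves with many missing degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\gamma$ be a polynomial curve in $\Z^d$ whose components have distinct degrees, the largest being $k$. We prove the $\ell^p$-improving conjecture for the discrete averages along $\gamma$, for all exponents including the critical one, whenever the degrees missing from $\gamma$ add up to at most $\max(k-1,k^2/8)$. This covers, for instance, the curves $(n^l,\ldots,n^k)$ with $l\le (k+1)/2$. For $k\geq4$ we deduce the exact range of boundedness of the discrete fractional integrals along these curves. The proof of the critical estimate uses no mean value estimates: it rests on an incidence bound for the moment curve, obtained by a $\pp$-adic multi-scale argument.
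\end{abstract}

\maketitle

\section{Introduction}
Let $P_1,\ldots,P_d\in\Z[X]$ satisfy $1\le\deg P_1<\ldots<\deg P_d=k$, and let
\[ \gamma(n)=(P_1(n),\ldots,P_d(n)). \]
We call $\gamma$ a \emph{curve of degree $k$}, and $D_\gamma:=\sum_j\deg P_j$ its \emph{total degree}. The total degree is largest for the moment curve $\Gamma(n)=(n,n^2,\ldots,n^k)$, where it equals $D_k:=k(k+1)/2$. This paper concerns the size, as $N\to\infty$, of the $\ell^p\to\ell^q$ norms of the averages
\[ \A_Nf(\bm{x}):=\frac1N\sum_{n=1}^Nf(\bm{x}-\gamma(n)),\qquad \bm{x}\in\Z^d. \]
Dendrinos, Hughes and Vitturi \cite{DHV} proposed the following answer.

\begin{conjecture}\label{conj}
For all $1\le p\le q\le\infty$ and all $\epsilon>0$,
\begin{equation}\label{eq:conj}
\|\A_N\|_{\ell^p\to\ell^q}\lesssim_{\epsilon}N^\epsilon\big(N^{-D_\gamma(1/p-1/q)}+N^{-1/q'}+N^{-1/p}\big).
\end{equation}
\end{conjecture}

The three terms are forced by a box, a point mass and the example dual to it. They coincide at the \emph{critical} exponents $p=2-1/D_\gamma$, $q=p'$, and the critical estimate implies all the others. The first term is strictly the largest in the \emph{supercritical regime}, where $D_\gamma(1/p-1/q)<\min(1/p,1/q')$; the remaining exponents are called \emph{subcritical}.

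The problem goes back to the work of Stein and Wainger \cite{SW1,SW2} on discrete fractional integrals, continued in \cite{IW,Oberlin,Pierce}. Conjecture \ref{conj} is known for quadratic polynomials and for the parabola \cite{DDL,DHV,HKLMY,HLY}. In higher degree two approaches have been used, and both count solutions of diophantine systems. On the supercritical side, Han, Kova\v{c}, Lacey, Madrid and Yang \cite{HKLMY} used Vinogradov's mean value theorem \cite{BDG,Wcubic} to obtain \eqref{eq:conj} for $q=p'$ and $1/p-1/p'\le 1/(k^2+k)$. On the subcritical side, \cite{DHV} combined Christ's method of refinements \cite{Christ} with divisor bounds to reach $p=3/2$, $5/3$ and $7/4$ for three classes of curves, and Hughes \cite{Hughes} extended this to $p=2-1/(d+1)$ for all curves of degree $k\ge2$.

Counting solutions is particularly difficult when some degrees are missing from $\gamma$, because the system is then no longer translation invariant. The expected bound $N^{D_\gamma+\epsilon}$ for the number of solutions in $2D_\gamma$ variables has only recently been proved for $(n^2,\ldots,n^k)$, by Wooley \cite{Wsub,Wdual}, and to our knowledge it is open already for $(n,n^3)$. We show that Conjecture \ref{conj} can be proved for a large class of curves without such information.

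\subsection{Main results}
Define the \emph{defect} of a curve of degree $k$ to be $\omega(\gamma):=D_k-D_\gamma$, the sum of the missing degrees, and put
\[ \omega_k:=\max\big(k-1,\lfloor k^2/8\rfloor\big),\qquad L_k:=D_k-\omega_k. \]

\begin{theorem}\label{thm:main}
Let $\gamma$ be a curve of degree $k\ge2$ with $\omega(\gamma)\le\omega_k$.
\begin{enumerate}[(i)]
\item Conjecture \ref{conj} holds for $\gamma$, for all $1\le p\le q\le\infty$.
\item If $k\ge4$, then throughout the supercritical regime it holds with $\epsilon=0$.
\end{enumerate}
\end{theorem}

\begin{remark}
The defect may be about a quarter of $D_k$. The hypothesis holds whenever at most one degree is missing, whenever $d\ge 7k/8$, and whenever the degrees are $l,l+1,\ldots,k$ with $l\le(k+1)/2$.
\end{remark}

For $0<\lambda<1$ let $\mathcal{I}_\lambda f(\bm{x}):=\sum_{n\ge1}n^{-\lambda}f(\bm{x}-\gamma(n))$. Theorem \ref{thm:main} solves the problem of Stein and Wainger for the same curves.

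\begin{corollary}\label{cor:frac}
Let $\gamma$ be a curve of degree $k\ge4$ with $\omega(\gamma)\le\omega_k$. Then $\mathcal{I}_\lambda$ is bounded from $\ell^p(\Z^d)$ to $\ell^q(\Z^d)$ if and only if
\[ \frac1q\le\frac1p-\frac{1-\lambda}{D_\gamma},\qquad \frac1q<\lambda,\qquad \frac1p>1-\lambda. \]
\end{corollary}

We do not prove the conjecture for curves of larger defect, such as $n^k$ with $k\geq 3$. For these we obtain part of the supercritical regime.

\begin{theorem}\label{thm:all}
Let $\gamma$ be any curve of degree $k\ge2$ and let $L=\max(D_\gamma,L_k)$. Then \eqref{eq:conj} holds for $q=p'$ and $2-1/L\le p\le2$.
\end{theorem}

\begin{remark}
For a single polynomial of degree $k$ the range is $1/p-1/p'\le1/(2L_k-1)$, where $2L_k-1=\frac34k^2+O(k)$. The Hausdorff--Young argument of \cite{DHV,HKLMY}, used with the mean value estimates of \cite{Wnested}, gives $k^2-O(k)$ in place of this number. For $n^4$ and $n^5$ we obtain $13$ and $21$, where \cite[Table 1]{DHV} gives $46/3$ and $23$.
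\end{remark}

These results come from an incidence bound for the moment curve. For finite sets $E,F$ write
\[ I_\gamma(E,F):=|\{(\bm{x},\bm{y},n)\in F\times E\times[1,N]:\bm{x}-\bm{y}=\gamma(n)\}|. \]

\begin{theorem}\label{thm:inc}
Let $k\ge2$ and $L\ge L_k$. For all finite $E,F\subset\Q^k$ and all $\epsilon>0$,
\begin{equation}\label{eq:inc}
I_\Gamma(E,F)\lesssim_\epsilon N^\epsilon\Big(N^{1-\frac{D_k}{2L-1}}(|E||F|)^{\frac{L}{2L-1}}+|E|+|F|\Big).
\end{equation}
\end{theorem}

For $L=D_k$ this is the critical estimate for $\Gamma$. For $L<D_k$ it would be false without the last two terms. Its content is that, once point masses and their duals are excluded, the supercritical power of $N$ remains correct well inside the subcritical regime. (The ``sharpened'' inequalities in \cite[Section 3]{DHV} are an instance of this phenomenon.) The surplus is what pays for restoring the missing degrees of $\gamma$.

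Let us describe the proof of Theorem \ref{thm:inc}. As in the method of refinements, we bound the number of incidences from below in terms of the average degrees $N^\alpha$ and $N^\beta$ of the incidence graph. We do so by counting the $\pp$-adic cells that the incidences occupy. The cells are analogues of the two-parameter Carnot--Carath\'eodory balls of Tao and Wright \cite{TW}, and we refine them one small range of scales at a time, in the spirit of \cite{HS}. Refinement in one parameter is governed by the multilinear Kakeya inequality \cite{BCT}, for which we follow Guth's argument \cite{Guth}. Refinement in the other is governed by the same problem in degree $k-1$. This gives a sharp bound when $\alpha=\beta$, and in general it handles defects up to $k-1$. To go further we show that in a nearly extremal graph $\alpha$ may be taken small, and that the two parameters along a path of length two then essentially determine each other. Localising both parameters produces two problems of degree about $k/2$, whence the number $k^2/8$. The passage to lower degrees by localising near two separated points is familiar from efficient congruencing \cite{Wnested} and from \cite{GLYZ}.

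Section \ref{sec:prelim} deduces the other results from Theorem \ref{thm:inc} and recalls the notion of dimension that we use for bookkeeping. Section \ref{sec:method} proves Theorem \ref{thm:inc} conditionally on two lower bounds for numbers of cells, and Section \ref{sec:cells} proves these.

\subsection*{Notation and basic facts}
We write $A\lesssim B$ for $A\le CB$, where $C$ may depend on the curve, on the exponents and on any subscripts, but not on $N$ or on the sets involved. In $[1,N]$ and similar boxes only integers are counted. We put $Q_k:=D_k+1$, and note that
\[ Q_k-k=Q_{k-1}\ge k\quad(k\ge1),\qquad L_k\ge Q_k/2\quad(k\ge2). \]

\section{Preliminaries}\label{sec:prelim}

\subsection{Restoring the missing degrees}\label{sec:lift}
We use the lifting argument of \cite{HKLMY}. Let $J\subset[1,k]$ be the set of missing degrees and $\omega=\omega(\gamma)$. Then $(\gamma(n),(n^j)_{j\in J})=T\Gamma(n)+\bm{c}$ for some $T\in GL_k(\Q)$ and $\bm c\in\Z^k$. Given finite non-empty $E,F\subset\Z^d$, put
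\[ E':=T^{-1}\Big(E\times\prod_{j\in J}[-N^j,N^j]\Big),\qquad F':=T^{-1}\Big(\Big(F\times\prod_{j\in J}[1,N^j]\Big)-\bm{c}\Big). \]
Every incidence between $E$ and $F$ has $N^\omega$ lifts, so
\begin{equation}\label{eq:lift}
I_\Gamma(E',F')\ge N^\omega I_\gamma(E,F),\qquad |E'|\lesssim N^\omega|E|,\qquad |F'|=N^\omega|F|.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:all} and of Theorem \ref{thm:main}(i)]
Let $L=\max(D_\gamma,L_k)$. Theorem \ref{thm:inc} and \eqref{eq:lift} give
\[ I_\gamma(E,F)\lesssim_\epsilon N^\epsilon\Big(N^{1-\frac{D_\gamma}{2L-1}}(|E||F|)^{\frac{L}{2L-1}}+|E|+|F|\Big). \]
If $|E|$ is the largest of the three terms, we take a geometric mean with the trivial bound $I_\gamma\le N|F|$ and get $I_\gamma\lesssim_\epsilon N^\epsilon|E|^{L/(2L-1)}(N|F|)^{(L-1)/(2L-1)}$. Since $L\ge D_\gamma$, this is at most $N^\epsilon$ times the first term. The same applies to $|F|$. As $I_\gamma(E,F)=N\langle\A_N\bm1_E,\bm1_F\rangle$, we have in all cases
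\begin{equation}\label{eq:rwt}
\langle\A_N\bm1_E,\bm1_F\rangle\lesssim_\epsilon N^{\epsilon-\frac{D_\gamma}{2L-1}}(|E||F|)^{\frac{L}{2L-1}},
\end{equation}
which is the restricted weak-type form of \eqref{eq:conj} at $p=2-1/L$, $q=p'$.

Trivially $\|\A_N\|_{\ell^p\to\ell^p}\le1$ and $\|\A_N\|_{\ell^1\to\ell^\infty}\lesssim N^{-1}$. Real interpolation along the line $q=p'$ gives strong-type bounds at points arbitrarily close to $p=2-1/L$ on either side. The Riesz--Thorin theorem then gives \eqref{eq:conj} at that point, and hence for $2-1/L\le p\le 2$. If $\omega\le\omega_k$ then $L=D_\gamma$ and the point is the critical one. Together with $(0,0)$, $(1,1)$ and $(1,0)$ it divides the $(1/p,1/q)$ diagram into three triangles, on each of which the exponent in \eqref{eq:conj} is affine. One more application of the Riesz--Thorin theorem finishes the proof.
\end{proof}

\subsection{Removing the $\epsilon$; fractional integrals}
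The arguments here are of a standard kind, going back to Bourgain \cite{B85,B93}. Let $S(\bm\xi)=\sum_{n\le N}e^{2\pi i\bm\xi\cdot\Gamma(n)}$. We use the following major arc estimate: there is $c=c(k)>0$ such that
\begin{equation}\label{eq:major}
\int_{\{\bm\xi\in\mathbb{T}^k:\,|S(\bm\xi)|\ge N^{1-c}\}}|S(\bm\xi)|^r\,d\bm\xi\lesssim N^{r-D_k}\qquad\text{for every } r>D_k+2.
\end{equation}
It follows from Weyl's inequality and the convergence, for these $r$, of the singular series and the singular integral of Tarry's problem \cite[Theorems 1.3 and 2.4]{ACK}; see \cite[Section 7]{Wrestr}.

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Write $G=(|E||F|)^{1/2}$ and $\langle\A_N\bm1_E,\bm1_F\rangle=\mu G$, so that $\mu\le 1$. Fix $r>2D_\gamma-1$. Since $k\ge4$ we have $r>2L_k-1\ge D_k+2$. We claim that
\begin{equation}\label{eq:noeps}
G\gtrsim\mu^rN^{D_\gamma}.
\end{equation}
We may assume that $N$ is large. By \eqref{eq:rwt}, $G\gtrsim_\epsilon\mu^{2D_\gamma-1}N^{D_\gamma-\epsilon}$, and this suffices if $\mu\le N^{-c/2}$. Otherwise let $G'=(|E'||F'|)^{1/2}\lesssim N^\omega G$. Apply Plancherel's theorem in each coset of $\Z^k$ and split the integral according to whether $|S|\le\nu N$. For $\nu\ge N^{-c}$, \eqref{eq:major} gives
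\[ \mu N^{1+\omega}G\le I_\Gamma(E',F')\le\nu NG'+C\nu^{1-r}N^{1-D_k}G'^2. \]
Taking $\nu$ to be a small multiple of $\mu$ proves \eqref{eq:noeps}.

Now \eqref{eq:noeps} is the restricted weak-type estimate without loss at $q=p'$, $1/p-1/p'=1/r$. It holds for all $r>2D_\gamma-1$, so real interpolation upgrades it to strong type. Interpolation with the diagonal covers the supercritical regime.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:frac}]
Necessity follows by testing $\mathcal I_\lambda$ on boxes with sides comparable to $N^{\deg P_j}$, and testing it and its adjoint on a point mass. For sufficiency we use $|\mathcal{I}_\lambda f|\lesssim\sum_{j\ge0}2^{j(1-\lambda)}\A_{2^j}|f|$. If all three inequalities are strict, the norms are summable by Theorem \ref{thm:main}(i). If the first is an equality, then $(1/p,1/q)$ is interior to the supercritical regime. It is then the midpoint of two supercritical points with $D_\gamma(1/p_\pm-1/q_\pm)=1-\lambda\pm\kappa$, $\kappa>0$, and by Theorem \ref{thm:main}(ii)
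\[ \langle\mathcal{I}_\lambda\bm1_E,\bm1_F\rangle\lesssim\sum_j\min_\pm2^{\mp j\kappa}|E|^{1/p_\pm}|F|^{1/q_\pm'}\lesssim|E|^{1/p}|F|^{1/q'}. \]
This holds along an open segment of exponents with $p<q$, so real interpolation gives the strong type.
\end{proof}

\subsection{Coarse dimension}\label{sec:dim}
To avoid repeated pigeonholing we use Hrushovski's coarse pseudofinite dimension \cite{Hr}, as presented by Bays and Breuillard \cite{BB}. It obeys the same rules as Shannon entropy divided by $\log N$.

Let $\sQ$ be an ultrapower of $\Q$ along a non-principal ultrafilter on $\mathbb N$, and let $N\in\sZ$ be positive and infinite. We regard $\sQ$ as a structure in a countable language whose symbols denote internal objects. The language contains the ordered field structure, $\sZ$, $N$, the internal sets under study, exponentiation of integers, the valuations of $\Q$ at primes, and an enumeration of each $\Q^j$. By adding symbols countably many times, we arrange that in every definable family of sets hyperfiniteness and cardinality are definable in terms of the parameter. The structure is \emph{saturated}: a countable family of definable sets with the finite intersection property has a common point.

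All tuples below are finite. We say that $y$ is a \emph{function of} $C$ if $\{y\}$ is definable with parameters $C$. Two tuples have the same \emph{type} over $C$ if they lie in the same sets definable over $C$. A class of a definable equivalence relation, such as a residue class, is identified with its first element in the enumeration.

For a hyperfinite set $S$ let $\delta(S)\in[-\infty,\infty]$ be the standard part of $\log|S|/\log N$. For tuples $x,C$ put
\[ \delta(x\mid C):=\inf\{\delta(S):x\in S,\ S\text{ hyperfinite and definable over }C\}, \]
and write $\delta(x)$ if $C$ is empty. We only consider tuples with $\delta(x)<\infty$. The number $\delta(x\mid C)$ is non-negative, depends only on the type of $(x,C)$, does not increase when $C$ is enlarged, and vanishes if $x$ is a function of $C$.

\begin{lemma}\label{lem:dim}
\begin{enumerate}[(i)]
\item (Chain rule) $\delta(x,y\mid C)=\delta(x\mid C)+\delta(y\mid x,C)$.
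\item If $S\neq\emptyset$ is definable without parameters and $\delta(S)<\infty$, then $\delta(x)=\delta(S)$ for some $x\in S$.
\item Given $x,B,C$, there is $\tilde x$ of the same type as $x$ over $C$ with $\delta(\tilde x\mid B,C)=\delta(x\mid C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $S\ni x$ be definable over $C$, let $T_x\ni y$ be definable over $(x,C)$, and let $r>\delta(T_x)$ be rational. The set $\{(x',y'):x'\in S,\ y'\in T_{x'},\ |T_{x'}|\le N^r\}$ contains $(x,y)$ and has dimension at most $\delta(S)+r$. Conversely, let $U\ni(x,y)$ be definable over $C$ and let $r<\delta(y\mid x,C)$ be rational. The set of $x'$ whose fibre in $U$ has at least $N^r$ elements contains $x$ and has dimension at most $\delta(U)-r$.

(ii), (iii) A set cannot be covered by finitely many sets of smaller dimension. By saturation, some $\tilde x$ lies in every set definable over $C$ that contains $x$, and in no set definable over $(B,C)$ of dimension less than $\delta(x\mid C)$. This is (iii), and (ii) is proved in the same way.
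\end{proof}

When $B=x$ we call $\tilde x$ an \emph{independent copy} of $x$ over $C$. By the chain rule, $x$ is then also an independent copy of $\tilde x$. The chain rule also gives
\begin{equation}\label{eq:cost}
\delta(x\mid C)-\delta(z)\le\delta(x\mid C,z)\le\delta(x\mid C).
\end{equation}
A tuple $C$ can be added to the language as constants. Every statement below therefore also holds \emph{over $C$}, that is, with all dimensions conditioned on $C$.

\section{A $\pp$-adic method of refinements}\label{sec:method}
Fix a prime $\pp>k$ and write $Q=Q_k$. Let $\OO:=\{x\in\sQ:\operatorname{ord}_\pp x\ge0\}$, and let $v(x)$ be the standard part of $\operatorname{ord}_\pp(x)\log\pp/\log N$, with $v(0)=\infty$. For real $s\ge0$ let $\pi_s$ be the largest power of $\pp$ not exceeding $N^s$. Thus $v(\pi_s)=s$, and $\pi_{s+s'}$ equals $\pi_s\pi_{s'}$ or $\pp\pi_s\pi_{s'}$. For $t\in\OO$ let $t_s\in[0,\pi_s)$ be the residue of $t$ modulo $\pi_s$. Then $t_0=0$ and
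\begin{equation}\label{eq:lip}
\delta(t_{s'}\mid t_s)\le s'-s\qquad(s\le s').
\end{equation}

A power of $\pp$ with finite $v$ lies in a definable set of size $O(\log N)$. By \eqref{eq:cost}, conditioning on finitely many such powers changes no dimension, and we use them as parameters without comment. Quantities such as $\delta(t_s\mid Y)$ depend only on the type of $(Y,t)$: this is clear for rational $s$, and extends to all $s$ by \eqref{eq:lip}.

\subsection{Reformulation of the incidence bound}
A \emph{configuration} of degree $k$ and depth $m>0$ is a triple $(X,Y,t)\in\sQ^k\times\sQ^k\times\OO$ such that every coordinate of $X-Y-\Gamma(t)$ has $v>km$. Its \emph{profiles} are
\[ a(s):=\delta(t_s\mid X),\qquad b(s):=\delta(t_s\mid Y). \]
They are non-decreasing and $1$-Lipschitz, and they vanish at $0$. The \emph{reflection} $(X,Y,t)\mapsto(-Y,-X,t)$ exchanges them. We call $s$ a \emph{branching scale} of $a$ if $a(s')>a(s)$ for all $s'>s$. If $0\le c<\sup a$, then the largest $s$ with $a(s)=c$ is a branching scale.

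A configuration is \emph{exact of length $\ell$}, where $0<\ell\le1$, if $X-Y=\Gamma(t)$, $t\in\sZ$, $|t|\le N^{\ell'}$ for every real $\ell'>\ell$, and both of
\[ \alpha:=\delta(t\mid X),\qquad\beta:=\delta(t\mid Y) \]
are positive. It then has every depth, and $\alpha=a(\ell)\le\ell$, $\beta=b(\ell)\le\ell$. We write
\[ h:=\delta(X,Y,t)=\delta(X)+\alpha=\delta(Y)+\beta. \]

\begin{proposition}\label{prop:main}
Every exact configuration of degree $k\ge2$ and length $\ell$ satisfies
\[ h\ge Q\ell-L_k(2\ell-\alpha-\beta). \]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:inc}, assuming Proposition \ref{prop:main}]
Split $F$ according to cosets of $\Z^k$ and cubes of side $N^k$. Pair each piece with the part of $E$ that lies in the same coset and in the tripled cube. The parts of $E$ have bounded overlap and $L/(2L-1)\ge1/2$, so it suffices to prove \eqref{eq:inc} for each pair. We may thus assume $|E|,|F|\lesssim N^{k^2}$.

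If \eqref{eq:inc} fails for some $\epsilon>0$, there is a sequence of examples in which the ratio of its two sides tends to infinity. Since $I_\Gamma\le N|E|$, also $N\to\infty$. Pass to the ultraproduct and use Lemma \ref{lem:dim}(ii) to choose an incidence $(X,Y,t)$ whose dimension $h$ is that of the set of all incidences. Then $\alpha\ge h-\delta(F)\ge\epsilon$ and $\beta\ge h-\delta(E)\ge\epsilon$, so the configuration is exact of length $1$. Hence
\[ h\ge Q-L(2-\alpha-\beta)\ge Q-2L+L\big(2h-\delta(E)-\delta(F)\big). \]
This says $h\le1-\frac{D_k}{2L-1}+\frac{L}{2L-1}(\delta(E)+\delta(F))$, contrary to the choice of the examples.
\end{proof}

\subsection{Cells}
For $Y\in\sQ^k$ and a polynomial $R(u)=\sum_{i<k}r_iu^i$ over $\sQ$ put
\[ \langle Y,R\rangle:=\sum_{i<k}\frac{r_iY_{i+1}}{i+1},\qquad\text{so that}\qquad\langle\Gamma(\tilde t)-\Gamma(t),R\rangle=\int_t^{\tilde t}R. \]
For a power $\varpi$ of $\pp$ define the $\OO$-module
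\[ \M(t,\sigma;\varpi):=\{R:\deg R<k,\ \varpi R(t+\pi_\sigma u)\in\OO[u]\}. \]
It has the basis $\varpi^{-1}((u-t_\sigma)/\pi_\sigma)^i$, $0\le i<k$. It depends on $t$ only through $t_\sigma$, and it increases with $\sigma$ and $\varpi$. If $\varpi R(t+\pi_\sigma u)=\sum_ic_iu^i$, then
\begin{equation}\label{eq:int}
\int_t^{t+\Delta}R=\frac{\Delta}{\varpi}\sum_{i<k}\frac{c_i}{i+1}\Big(\frac{\Delta}{\pi_\sigma}\Big)^i.
\end{equation}
In particular the integral lies in $\OO$ when $R\in\M(t,\sigma;\varpi)$ and $\Delta$ is divisible by both $\varpi$ and $\pi_\sigma$.

Let $[Y]_\M$ denote the class of $Y$ modulo the group of those $Z$ with $\langle Z,R\rangle\in\OO$ for all $R\in\M$. For a configuration of depth $m$ and for $0\le\sigma\le s\le m$, define the \emph{cell}
\[ B_Y(\sigma,s):=\big(t_\sigma,[Y]_{\M(t,\sigma;\pi_s)}\big), \]
and similarly $B_X(\sigma,s)$. The coefficients of any $R\in\M(t,\sigma;\pi_s)$ have $v\ge-ks$, and so
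\begin{equation}\label{eq:err}
v\big(\langle X-Y-\Gamma(t),R\rangle\big)>k(m-s)\ge0.
\end{equation}
By \eqref{eq:int} and \eqref{eq:err}, $Y$ and $X-\Gamma(t_s)$ have the same class. We therefore have the following properties.
\begin{enumerate}[(C1)]
\item $B_Y(\sigma,s)$ is a function of $(Y,t_\sigma)$, and also a function of $(X,t_s)$.
\item $B_X(s,s)$ and $B_Y(s,s)$ are functions of each other.
\item $B_Y(\sigma,s)$ is a function of $B_Y(\sigma',s')$ if $\sigma\le\sigma'$ and $s\le s'$.
\end{enumerate}

\subsection{Two lower bounds}
The two lemmata of this subsection are proved in Section \ref{sec:cells}.

\begin{lemma}\label{lem:A}
Consider a configuration of degree $k\geq 1$ and depth $m$, and let $\sigma\le s<m$. Suppose that $s$ is a branching scale of $a$ and that $b$ has a branching scale in $[0,\sigma]$. Then
\[ \delta(B_Y(\sigma,s))\ge k\,a(s)+(Q-k)\,b(\sigma). \]
\end{lemma}

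\begin{corollary}\label{cor:M}
If $a(m),b(m)>0$, then
\[ \delta(B_Y(m,m))\ge k\max(a(m),b(m))+(Q-k)\min(a(m),b(m)). \]
In particular, $\delta(B_Y(m,m))\ge Q\min(a(m),b(m))$ for every configuration of depth $m$.
\end{corollary}

\begin{proof}
Let $s_a$ be the least $s$ with $a(s)=a(m)$, and define $s_b$ likewise. By reflection and (C2) we may assume $s_b\le s_a$. There are branching scales $s$ of $a$ increasing to $s_a$, and eventually $b(s)>0$. Apply Lemma \ref{lem:A} with $\sigma=s$, use (C3) and pass to the limit. This gives the lower bound $ka(m)+(Q-k)b(m)$, which suffices since $Q-k\ge k$.
\end{proof}

For the second bound we follow a path of length two. Given an exact configuration, let $(Y',t')$ be an independent copy of $(Y,t)$ over $X$, so that $Y+\Gamma(t)=X=Y'+\Gamma(t')$. The chain rule gives $\delta(X,t,t')=h+\alpha$, and hence
\begin{equation}\label{eq:path}
\delta(t,t'\mid Y)=\delta(t,t'\mid Y')=\alpha+\beta,\qquad\delta(t'\mid Y,t)=\delta(t\mid Y',t')=\alpha.
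\end{equation}
Put
\[ \kappa:=\delta(t\mid Y,t'),\qquad\kappa':=\delta(t'\mid Y',t). \]

\begin{lemma}\label{lem:B}
Let $k\ge8$ and $j=\lfloor k/2\rfloor-1$. Consider an exact configuration of length $\ell$ for which $0$ is a branching scale of $a$, and suppose that $\alpha,\kappa,\kappa'<\eta$. Then
\[ h\ge\Big(Q_j+\frac{k-1}2\Big)\beta-\Big(k+\frac{Q_j}{j}\Big)(\ell-\beta)-O_k(\eta). \]
\end{lemma}

\subsection{Extremal configurations and proof of Proposition \ref{prop:main}}
Write $L=L_k$. If $k\le7$ then $L=Q-k$, and the proposition follows from Corollary \ref{cor:M} with $m=\ell$, because $h\geq\delta(B_Y(\ell,\ell))$ and $\alpha,\beta\le\ell$.

Let $k\ge8$ and put
\[ \Psi:=Q\ell-L(2\ell-\alpha-\beta)-h. \]
Let $\Psi^*\le Q$ be the supremum of $\Psi$ over all exact configurations, of all lengths and over all tuples of parameters. We must show that $\Psi^*\le0$. Fix $\eta>0$ and a configuration with $\Psi>\Psi^*-\eta/2$.

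\subsubsection*{Step 1: we may assume that $\alpha<\eta/2$ and that $0$ is a branching scale of $a$}
By reflection, assume that $a$ reaches the value $\alpha$ no later than $b$ reaches the value $\beta$. Choose a branching scale $\sigma$ of $a$ with $\alpha-\eta/2<a(\sigma)<\alpha$. Then $\sigma<\ell$ and $b(\sigma)<\beta$, so the largest $s$ with $b(s)=b(\sigma)$ is a branching scale of $b$. Let $B=B_X(\sigma,s)$ and $\mu=a(\sigma)+b(\sigma)\le2\sigma$. We claim that
\begin{equation}\label{eq:outer}
\delta(B)\ge Q\mu/2.
\end{equation}
The reflected form of Lemma \ref{lem:A} gives $\delta(B)\ge kb(\sigma)+(Q-k)a(\sigma)$, which suffices if $b(\sigma)\le a(\sigma)$. Otherwise $b(\sigma)>0$. Then (C2), (C3) and Lemma \ref{lem:A} give $\delta(B)\ge\delta(B_Y(\sigma,\sigma))\ge ka(\sigma)+(Q-k)b(\sigma)$, which again suffices.

Write $t=t_\sigma+\pi_\sigma\tau$. Then $\Gamma(t)=\Gamma(t_\sigma)+A\Gamma(\tau)$, where the invertible matrix $A$ is a function of $t_\sigma$. Consider, over $B$, the configuration
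\[ \big(A^{-1}(X-\Gamma(t_\sigma)),\,A^{-1}Y,\,\tau\big), \]
and mark its invariants with a subscript $1$. Since $B$ contains $t_\sigma$ and is a function both of $(X,t_\sigma)$ and of $(Y,t_s)$, we have
\[ a_1(r)=a(\sigma+r)-a(\sigma),\quad\alpha_1=\alpha-a(\sigma),\quad\beta_1\ge\beta-b(\sigma),\quad h_1=h-\delta(B). \]
The new configuration is therefore exact of length $\ell-\sigma$ and has the two required properties. By \eqref{eq:outer},
\[ \Psi_1-\Psi\ge(L-Q/2)(2\sigma-\mu)\ge0. \]
We replace the original configuration by the new one.

\subsubsection*{Step 2: we have $\kappa,\kappa'<\eta$}
By symmetry between $(Y,t)$ and $(Y',t')$ assume $\kappa\le\kappa'$. We may also assume $\kappa'>0$. Put $Z:=Y-\Gamma(t')=Y'-\Gamma(t)$, and mark the invariants of the configuration $(Y,Z,t')$ with a subscript $2$. By \eqref{eq:path} and $\kappa\le\beta$,
\[ \alpha_2=\alpha+\beta-\kappa>0,\qquad\beta_2\ge\delta(t'\mid Z,t)=\kappa',\qquad h_2=h+\alpha-\kappa. \]
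This configuration is thus exact of length $\ell$, and
\[ \eta/2>\Psi_2-\Psi\ge L(\kappa'-\kappa)+\kappa-\alpha\ge\kappa'-\alpha. \]
Hence $\kappa\le\kappa'<\eta$.

\subsubsection*{Step 3: conclusion}
Lemma \ref{lem:B} now gives $h\ge g\ell-g'(\ell-\beta)-O_k(\eta)$, where $g=Q_j+(k-1)/2$ and $g'=g+k+Q_j/j$. The number $g-1$ equals $(k^2-1)/8$ for odd $k$ and $(k^2+2k-4)/8$ for even $k$. So $g\ge\lfloor k^2/8\rfloor+1=Q-L$. Moreover
\[ g'=\frac{(j+1)^2}{2}+\frac{j+1}{j}+\frac{3k-1}2\le\frac{k^2}8+\frac{3k}2+\frac56\le\frac{3k^2}{8}+\frac k2\le L. \]
Therefore
\[ \Psi=(Q-L)\ell-L(\ell-\beta)+L\alpha-h\le O_k(\eta). \]
Letting $\eta\to0$ we obtain $\Psi^*\le0$. This proves Proposition \ref{prop:main}, subject to Lemmata \ref{lem:A} and \ref{lem:B}. \qed

\section{Lower bounds for the number of cells}\label{sec:cells}
We prove Lemma \ref{lem:A} by induction on $k\ge 1$, keeping the same prime $\pp$. Throughout this section we may therefore use Corollary \ref{cor:M} in every degree $1\le j<k$. The first lemma explains the role of branching scales.

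\begin{lemma}\label{lem:branch}
Let $s$ be a branching scale of $a$. There are pairs $(Y^1,t^1)=(Y,t)$, $(Y^2,t^2),\ldots$, all of the same type over $(X,t_s)$, with $v(t^i-t^l)=s$ for $i\ne l$.
\end{lemma}

\begin{proof}
Suppose that the first $i-1$ pairs have been chosen. For $s'>s$ we have $\delta(t_{s'}\mid X,t_s)>0$. So on every set that is definable over $(X,t_s)$ and contains $(Y,t)$, the last coordinate takes infinitely many values modulo $\pi_{s'}$. By saturation there is $(Y^i,t^i)$ of the required type with $t^i_{s'}\ne t^l_{s'}$ for all $l<i$ and all rational $s'>s$. Its type forces $t^i_s=t_s$.
\end{proof}

\subsection{Refining the second parameter}
This is a multilinear Kakeya estimate. We freeze the directions once, at a small cost, and then use the Loomis--Whitney argument on each short range of scales.

\begin{lemma}\label{lem:K}
If $\sigma\le s\le m$ and $\sigma$ is a branching scale of $b$, then
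\[ \delta\big(B_Y(\sigma,s)\mid B_Y(\sigma,\sigma)\big)\ge k\,(a(s)-a(\sigma)). \]
\end{lemma}

\begin{proof}
Assume $\sigma<s$. The reflected form of Lemma \ref{lem:branch} gives $(X^l,t^l)$, $1\le l\le k$, of the same type as $(X,t)$ over $(Y,t_\sigma)$, such that the numbers $\tau^l=(t^l-t_\sigma)/\pi_\sigma\in\OO$ satisfy $v(\tau^i-\tau^l)=0$ for $i\ne l$. Let $n$ be a large standard integer and put
\[ \theta=(s-\sigma)/n,\qquad s_r=\sigma+r\theta,\qquad B_r=B_Y(\sigma,s_r),\qquad z=(\tau^1_\theta,\ldots,\tau^k_\theta). \]
Then $\delta(z)\le k\theta$. The polynomial $V_i(u)=\prod_{l\ne i}(u-\tau^l_\theta)$ vanishes at $\tau^l_\theta$ for $l\ne i$, and $v(V_i(\tau^i_\theta))=0$.

Fix $1\le r<n$. Let $R_i(u)=\pi_{s_r}^{-1}V_i((u-t_\sigma)/\pi_\sigma)$, and let $w_i$ be the class of $\langle Y,R_i\rangle$ modulo $\pi_\theta\OO$. Since $R_i/\pi_\theta\in\M(t,\sigma;\pi_{s_{r+1}})$, each $w_i$ is a function of $(B_{r+1},z)$. Write $t^l=t^l_{s_r}+\pi_{s_r}y^l$. As $\pi_\theta$ divides $\pi_{s_r}/\pi_\sigma$, \eqref{eq:int} and \eqref{eq:err} give
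\[ \langle Y,R_i\rangle\equiv\langle X^l-\Gamma(t^l_{s_r}),R_i\rangle-y^lV_i(\tau^l_\theta)\pmod{\pi_\theta\OO}. \]
Put $C_l=(X^l,t^l_{s_r},z)$. The congruence shows that $w_i$ is a function of $C_l$ for $i\ne l$, and by (C1) so is $B_r$. It also shows that $(w_l,C_l)$ determines $y^l$ modulo $\pi_\theta$, and hence $t^l_{s_{r+1}}$, up to a set of dimension zero. By the chain rule,
\[ \delta(B_{r+1}\mid B_r)\ge\sum_{l=1}^k\delta(w_l\mid w_1,\ldots,w_{l-1},B_r,z)\ge\sum_{l=1}^k\delta(t^l_{s_{r+1}}\mid X^l,t^l_{s_r},z). \]
Summing over $r$ and using \eqref{eq:cost}, we get
\[ \delta(B_n\mid B_0)\ge\sum_{l=1}^k\delta(t^l_s\mid X^l,t^l_{\sigma+\theta},z)\ge k\big(a(s)-a(\sigma)-(k+1)\theta\big). \]
Now let $n\to\infty$.
\end{proof}

\subsection{Lowering the degree}
The next two lemmata are used in both of the remaining proofs. Given $t\in\OO$, $\sigma\ge0$, $\theta>0$ and $1\le j<k$, write
\begin{equation}\label{eq:U}
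\tau=\frac{t-t_\sigma}{\pi_\sigma},\qquad U_l(u)=\Big(\frac{u-\tau_\theta}{\pi_\theta}\Big)^l=\sum_{i=0}^jc_{li}u^i\qquad(1\le l\le j).
\end{equation}
The coefficients $c_{li}$ lie in $\pi_\theta^{-j}\OO$ and are functions of $t_{\sigma+\theta}$. Also $U_l(\tau+\pi_\theta u)\in\OO[u]$. From now on $\tau^i$ denotes a power of $\tau$.

\begin{lemma}\label{lem:step}
Let $Y,\tilde Y\in\sQ^k$ and let $C$ be a tuple. Suppose that $t_\sigma$, an element $\rho\in\OO$ with $v(\rho)=0$, and polynomials $R_0,\ldots,R_j$ of degree less than $k$ are functions of $C$, and that
\begin{equation}\label{eq:step}
v\big(\langle\tilde Y-Y,R_i\rangle-\rho\tau^i\big)>j\theta\qquad(0\le i\le j).
\end{equation}
Let $B$ be a tuple such that $t_{\sigma+\theta}$ and the classes modulo $\OO$ of $\langle Y,\sum_ic_{li}R_i\rangle$, $1\le l\le j$, are functions of $(B,C)$. Then
\[ \delta(B\mid C)\ge Q_j\min\big(\delta(t_{\sigma+\theta}\mid Y,C),\,\delta(t_{\sigma+\theta}\mid\tilde Y,C)\big). \]
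\end{lemma}

\begin{proof}
Let $w$ be the class of $\langle Y,R_0\rangle$ modulo $\pi_\theta^j\OO$. It is a function of $(Y,C)$, and by \eqref{eq:step} also of $(\tilde Y,C)$. Put $W=(\langle Y,R_i\rangle/\rho)_{1\le i\le j}$ and define $\tilde W$ likewise. By \eqref{eq:step}, $(\tilde W,W,\tau)$ is a configuration of degree $j$ and depth $\theta$. Apply Corollary \ref{cor:M} to it over $(C,w)$. Since $(W,w)$ is a function of $(Y,C)$ and $(\tilde W,w)$ is a function of $(\tilde Y,C)$, we get
\[ \delta(B_W(\theta,\theta)\mid C,w)\ge Q_j\min\big(\delta(\tau_\theta\mid Y,C),\,\delta(\tau_\theta\mid\tilde Y,C)\big). \]
On the right we may replace $\tau_\theta$ by $t_{\sigma+\theta}$, which $(\tau_\theta,C)$ determines up to $\pp$ choices.

The derivatives $U_1',\ldots,U_j'$ form a basis of the module that defines $B_W(\theta,\theta)$, and
\[ \rho\,\langle W,U_l'\rangle=\Big\langle Y,\sum_{i=0}^jc_{li}R_i\Big\rangle-c_{l0}\langle Y,R_0\rangle. \]
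Modulo $\OO$, the right-hand side is a function of $(B,C,w)$. Since $\OO/\rho\OO$ has dimension zero, $\delta(B_W(\theta,\theta)\mid B,C,w)=0$. Thus $\delta(B\mid C)\ge\delta(B_W(\theta,\theta)\mid C,w)$.
\end{proof}

\begin{lemma}\label{lem:sum}
Let $T_0,\ldots,T_n$ and $B_0,\ldots,B_n$ be sequences of tuples in which each term is a function of the next. Suppose that for every $r$ the tuple $B_r$ contains $T_r$, that $B_r$ is a function of $(Y,T_r)$ and also of $(\tilde Y,T_r)$, and that $\delta(T_r\mid Y)=\delta(T_r\mid\tilde Y)$. If $z$ is a tuple such that
\[ \delta(B_{r+1}\mid B_r,z)\ge Q_j\min\big(\delta(T_{r+1}\mid Y,B_r,z),\,\delta(T_{r+1}\mid\tilde Y,B_r,z)\big) \]
for all $r<n$, then $\delta(B_n\mid B_0)\ge Q_j\big(\delta(T_n\mid Y,T_0)-2\delta(z)\big)$.
\end{lemma}

\begin{proof}
The two entries of the minimum equal $x_r=\delta(T_{r+1}\mid Y,T_r,z)$ and $\tilde x_r=\delta(T_{r+1}\mid\tilde Y,T_r,z)$. Both are at most $y_r=\delta(T_{r+1}\mid Y,T_r)=\delta(T_{r+1}\mid\tilde Y,T_r)$, so the minimum is at least $x_r+\tilde x_r-y_r$. By the chain rule $\sum y_r=\delta(T_n\mid Y,T_0)$. By the chain rule and \eqref{eq:cost}, each of $\sum x_r$ and $\sum\tilde x_r$ is at least $\sum y_r-\delta(z)$. Summing over $r$ proves the lemma.
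\end{proof}

\subsection{Refining the first parameter and proof of Lemma \ref{lem:A}}

\begin{lemma}\label{lem:T}
If $\sigma_0\le\sigma_1\le s<m$ and $s$ is a branching scale of $a$, then
\[ \delta\big(B_Y(\sigma_1,s)\mid B_Y(\sigma_0,s)\big)\ge(Q-k)\,(b(\sigma_1)-b(\sigma_0)). \]
\end{lemma}

\begin{proof}
By (C1) the left-hand side is at least $\delta(t_{\sigma_1}\mid Y,t_{\sigma_0})$, and this settles the case $k=1$. Let $k\ge2$ and $j=k-1$, so that $Q_j=Q-k$. By (C3) and the continuity of $b$ we may assume $\sigma_0<\sigma_1<s$.

Lemma \ref{lem:branch} gives $(\tilde Y,\tilde t)$ of the same type as $(Y,t)$ over $(X,t_s)$ such that $\Delta=\tilde t-t$ is divisible by $\pi_s$ and $v(\Delta)=s$. Take $\theta=(\sigma_1-\sigma_0)/n$ so small that $k\theta<\min(s-\sigma_1,m-s)$. Let $\rho$ be the residue of $-\Delta/\pi_s$ modulo $\pi_{k\theta}$. Then $v(\rho)=0$ and $\delta(\rho)\le k\theta$. Put $T_r=t_{\sigma_0+r\theta}$ and $B_r=B_Y(\sigma_0+r\theta,s)$. The vectors $Y$ and $\tilde Y$ both have the class of $X-\Gamma(t_s)$, and $\tilde t_s=t_s$. So these sequences satisfy the assumptions in the first two sentences of Lemma \ref{lem:sum}.

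Fix $r<n$, let $\sigma=\sigma_0+r\theta$, and put $R_i(u)=\pi_s^{-1}((u-t_\sigma)/\pi_\sigma)^i$. Then $\pi_sR_i(t+\pi_\sigma u)=(\tau+u)^i$. By \eqref{eq:int} and \eqref{eq:err}, $\langle\tilde Y-Y,R_i\rangle$ differs from $-(\Delta/\pi_s)\tau^i$ by a quantity with $v\ge\min(s-\sigma,k(m-s))$. This proves \eqref{eq:step}. Moreover
\[ \sum_ic_{li}R_i(u)=\pi_s^{-1}U_l\big((u-t_\sigma)/\pi_\sigma\big)\in\M(t,\sigma+\theta;\pi_s). \]
Hence Lemma \ref{lem:step} applies with $C=(B_r,\rho)$ and $B=B_{r+1}$. Lemma \ref{lem:sum} with $z=\rho$ gives $\delta(B_n\mid B_0)\ge Q_j(b(\sigma_1)-b(\sigma_0)-2k\theta)$, and we let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:A}]
Let $\sigma_0\le\sigma$ be a branching scale of $b$. By (C2) and the reflected form of Lemma \ref{lem:T},
\[ \delta(B_Y(\sigma_0,\sigma_0))=\delta(B_X(\sigma_0,\sigma_0))\ge(Q-k)a(\sigma_0)\ge ka(\sigma_0). \]
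By Lemma \ref{lem:K}, passing to $B_Y(\sigma_0,s)$ adds at least $k(a(s)-a(\sigma_0))$ to the dimension. By Lemma \ref{lem:T}, passing on to $B_Y(\sigma,s)$ adds at least $(Q-k)(b(\sigma)-b(\sigma_0))$. Finally take $\sigma_0$ to be the least branching scale of $b$, so that $b(\sigma_0)=0$. This closes the induction.
\end{proof}

\subsection{Cells with two centres and proof of Lemma \ref{lem:B}}
We may assume $\beta>5\eta$, since otherwise the bound is trivial. For every $s>0$ we have $\delta(t'_s\mid X,t)\ge\alpha-\delta(t'\mid X,t'_s)=a(s)>0$, and so $t'_s\ne t_s$. Thus
\begin{equation}\label{eq:sep}
v(t-t')=0.
\end{equation}

\subsubsection*{A nearby path}
As $\sigma$ runs from $0$ to $\ell$, both $\delta(t,t'\mid Y,t_\sigma,t'_\sigma)$ and $\delta(t,t'\mid Y',t_\sigma,t'_\sigma)$ decrease continuously from $\alpha+\beta$ to $0$. Choose $\sigma_*$ at which the larger of them equals $\eta$, and put $T_*=(t_{\sigma_*},t'_{\sigma_*})$. The hypotheses are symmetric in $(Y,t)$ and $(Y',t')$, so we may assume that $\delta(t,t'\mid Y',T_*)=\eta$. By \eqref{eq:path},
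\begin{equation}\label{eq:mass}
2\sigma_*\ge\delta(T_*\mid Y)\ge\beta-\eta>4\eta.
\end{equation}

Let $(\tilde Y,\tilde t,\tilde t')$ be an independent copy of $(Y,t,t')$ over $(Y',T_*)$. Since $Y=Y'+\Gamma(t')-\Gamma(t)$, we have $\delta(\tilde t,\tilde t'\mid Y',t,t')=\eta$. If $\tilde t=t$, this dimension would be at most $\delta(\tilde t'\mid Y',\tilde t)=\kappa'<\eta$. If $\tilde t'=t'$, it would be at most $\delta(\tilde t\mid Y',\tilde t')=\alpha<\eta$. So $\Delta=\tilde t-t$ and $\Delta'=\tilde t'-t'$ are \emph{non-zero} integers, both divisible by $\pi_{\sigma_*}$. Let $\varpi$ and $\varpi'$ be the largest powers of $\pp$ dividing them. Because the configuration has length $\ell$,
\begin{equation}\label{eq:ss}
s:=v(\varpi)\in[\sigma_*,\ell],\qquad s':=v(\varpi')\in[\sigma_*,\ell].
\end{equation}
For every $R$ of degree less than $k$ we have
\begin{equation}\label{eq:two}
\langle\tilde Y-Y,R\rangle=-\int_t^{t+\Delta}R+\int_{t'}^{t'+\Delta'}R.
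\end{equation}

For $0\le\sigma,\sigma'\le\sigma_*$ define
\begin{gather*}
\M(\sigma,\sigma'):=\M(t,\sigma;\varpi)\cap\M(t',\sigma';\varpi'),\\
T(\sigma,\sigma'):=(t_\sigma,t'_{\sigma'}),\qquad B(\sigma,\sigma'):=\big(T(\sigma,\sigma'),[Y]_{\M(\sigma,\sigma')}\big).
\end{gather*}
By \eqref{eq:int} and \eqref{eq:two}, replacing $(Y,t,t')$ by $(\tilde Y,\tilde t,\tilde t')$ changes neither $T(\sigma,\sigma')$ nor $B(\sigma,\sigma')$. Hence along any sequence of pairs $(\sigma,\sigma')$ that is non-decreasing in both coordinates, these tuples satisfy the assumptions in the first two sentences of Lemma \ref{lem:sum}.

\subsubsection*{The sequence of scales}
Put $\bar\sigma=\sigma_*-\eta>\eta$, and take $\theta=(\bar\sigma-\eta)/n_0$ with $n_0$ so large that $k\theta<\eta$. Start from $(\sigma,\sigma')=(\eta,\eta)$. We allow the move $\sigma\mapsto\sigma+\theta$ if $\sigma<\bar\sigma$ and
\begin{equation}\label{eq:move}
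s'+(j+1)\sigma'-s-j\sigma\ge\eta.
\end{equation}
We allow the move $\sigma'\mapsto\sigma'+\theta$ under the same conditions with primed and unprimed letters exchanged. Make allowed moves until none is left, and let $T_r,B_r$, $0\le r\le n$, be the resulting tuples.

Condition \eqref{eq:move} holds whenever $s+j\sigma\le s'+j\sigma'$, and its counterpart holds otherwise. So at the end one of the coordinates equals $\bar\sigma$. Suppose that $\sigma=\bar\sigma>\sigma'$. Then $s+(j+1)\bar\sigma-s'-j\sigma'<\eta$, and \eqref{eq:ss} and \eqref{eq:mass} give
\[ j(\bar\sigma-\sigma')<\eta+(\ell-\sigma_*)-\bar\sigma\le\ell-\beta+3\eta. \]
The same holds with the coordinates exchanged. In all cases $\delta(T_*\mid T_n)\le(\ell-\beta)/j+5\eta$. Since $\delta(T_0)\le2\eta$, \eqref{eq:mass} yields
\begin{equation}\label{eq:total}
\delta(T_n\mid Y,T_0)\ge\beta-\frac{\ell-\beta}j-8\eta.
\end{equation}

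\subsubsection*{Each move is a problem of degree $j$}
Let $\rho,\rho'$ be the residues modulo $\pi_{k\theta}$ of the units $-\Delta/\varpi$ and $\Delta'/\varpi'$. Put $z=(\rho,\rho')$, so that $\delta(z)\le2k\theta$. Consider a move $\sigma\mapsto\sigma+\theta$ leading from $B_r$ to $B_{r+1}$, and use the notation \eqref{eq:U}. Moves in $\sigma'$ are treated identically, with $\rho'$ in place of $\rho$.

Write $x=t_\sigma$ and $x'=t'_{\sigma'}$. By \eqref{eq:sep}, $v(x-x')=0$. For $0\le i\le j$ let $H_i(u)$ be the product of $(u-x')^{j+1}$ with the Taylor polynomial of degree $j$ at $x$ of $(u-x)^i(u-x')^{-j-1}$. Then $\deg H_i\le2j+1<k$ and
\[ H_i\equiv(u-x)^i\pmod{(u-x)^{j+1}},\qquad H_i\equiv0\pmod{(u-x')^{j+1}}. \]
The coefficients of $H_i$ lie in $\Z[x,x',(x-x')^{-1}]$, so they have $v\ge0$. Put $R_i=\varpi^{-1}\pi_\sigma^{-i}H_i$, which is a function of $T_r$. Consider the two polynomials
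\begin{equation}\label{eq:small}
\varpi R_i(t+\pi_\sigma u)-(\tau+u)^i\qquad\text{and}\qquad\varpi'R_i(t'+\pi_{\sigma'}u).
\end{equation}
The coefficients of the first have $v\ge(j+1-i)\sigma\ge\eta$. Those of the second have $v\ge s'-s-i\sigma+(j+1)\sigma'\ge\eta$, by \eqref{eq:move}. Also $v(\Delta/\pi_\sigma)\ge\eta$. By \eqref{eq:int} and \eqref{eq:two}, $\langle\tilde Y-Y,R_i\rangle$ therefore differs from $-(\Delta/\varpi)\tau^i$ by a quantity with $v\ge\eta$, and \eqref{eq:step} follows.

Next let $R=\sum_ic_{li}R_i$. Since $v(c_{li})\ge-j\theta>-\eta$, the bounds for \eqref{eq:small} show that
\[ \varpi R(t+\pi_\sigma u)\in U_l(\tau+u)+\OO[u],\qquad\varpi'R(t'+\pi_{\sigma'}u)\in\OO[u]. \]
As $U_l(\tau+\pi_\theta u)\in\OO[u]$, it follows that $R\in\M(\sigma+\theta,\sigma')$. So Lemma \ref{lem:step} applies with $C=(B_r,z)$ and $B=B_{r+1}$. This verifies the last assumption of Lemma \ref{lem:sum}, and with \eqref{eq:total} we obtain
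\begin{equation}\label{eq:gain}
\delta(B_n\mid B_0)\ge Q_j\Big(\beta-\frac{\ell-\beta}j-12\eta\Big).
\end{equation}

\subsubsection*{The initial cell}
The module $\M(\eta,\eta)$ contains $\pi_{\sigma_*}^{-1}u^i$ for all $i<k$, so $B_0$ determines $Y$ modulo $\pi_{\sigma_*}$. Hence $(B_0,t_{\sigma_*})$ determines $X$ modulo $\pi_{\sigma_*}$, which is the cell $B_X(0,\sigma_*)$. Since $0$ is a branching scale of $a$, the reflected form of Lemma \ref{lem:K} gives
\[ \delta(B_0)\ge k\,b(\sigma_*)-\sigma_*\ge k(\beta-\ell+\sigma_*)-\sigma_*\ge\frac{k-1}2(\beta-\eta)-k(\ell-\beta). \]
Finally, $B_n$ is a function of $(Y,t,t')$ and of powers of $\pp$, so
\[ h+\alpha=\delta(Y,t,t')\ge\delta(B_n)=\delta(B_0)+\delta(B_n\mid B_0). \]
Together with \eqref{eq:gain} and $\alpha<\eta$, this proves Lemma \ref{lem:B} and completes the proofs of all the results. \qed

\end{document}
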